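\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sca}[2]{\langle #1,#2\rangle}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\tcut}{T_{cut}}
\newcommand{\pp}{$\mathbf{(P)}$}
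\newcommand{\pball}{$\mathbf{(P_{ball})}$}
\newcommand{\proll}{$\mathbf{(P_{roll})}$}
\newcommand{\ptype}{$\mathbf{(P_{type})}$}

\title{The plate-ball problem and optimal rolling of space forms\\ via entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Hammersley's problem of rolling a ball on a plane, without slipping or twisting, along the shortest path between two configurations. Its extremals are known to trace Euler elasticae, but their optimality has remained open.

With the orientation of the ball recorded by a unit quaternion, we determine the cut time of every extremal. We prove that the minimizer is unique outside an explicit hypersurface, and that metric balls are convex in suitable invariant coordinates. The problem with orientations in $SO(3)$ is then solved by comparing two lifts.

The same results hold for the rolling of any two space forms of different curvatures, in dimension two or three, with the exception of the cut time of abnormal geodesics. The proof identifies the sub-Riemannian distance with twice the least exponential type in an interpolation problem for entire functions.
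\end{abstract}

\section{Introduction}

The subject of this paper is a problem posed by Hammersley \cite{ham} in 1983, now called the plate-ball problem.
\begin{description}
\item[\pp] A ball of radius one lies on a plane. Fix an initial and a final configuration, each made of a contact point and an orientation of the ball. Roll the ball from the first to the second, without slipping or twisting, so that the path of the contact point is as short as possible.
\end{description}
Describing the orientation by a unit quaternion $q=q_0+q_1\qi+q_2\qj+q_3\qk$, one gets an optimal control problem.
\begin{description}
\item[\pball] Fix a final point in $\R^2\times S^3$. Among the bounded controls $(u_1,u_2):[0,T]\to\R^2$ that steer $(0,0,1)$ to it, solve
\begin{gather*}
\dot x=u_1,\qquad \dot y=u_2,\qquad \dot q=\tfrac12\, q\,(u_2\qi-u_1\qj),\\
\int_0^T\sqrt{u_1^2+u_2^2}\,dt\to\min\qquad(T\text{ free}).
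\end{gather*}
\end{description}
Since $q$ and $-q$ give the same orientation, a solution of \pp\ is the shorter of two solutions of \pball.

Arthurs and Walsh \cite{aw} reduced the extremals to the pendulum equation, and Jurdjevic \cite{jur} showed that the contact point traces an Euler elastica. Extremals for other spaces of constant curvature were studied in \cite{jz}. These are necessary conditions, and they leave open the main question.
\begin{description}
\item[Q1)] Which arcs of elasticae are {\bf global minimizers}?
\end{description}
Sachkov \cite{sac} found the Maxwell points produced by reflections of the elastica, and so obtained an upper bound for the cut time. Its asymptotics for elasticae of small amplitude were studied in \cite{ms,mp}. Optimality is stated as an open problem in \cite{mp}, and we know of no later solution; see \cite{survey} for a survey of this class of problems. The second question concerns the boundary value problem.
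\begin{description}
\item[Q2)] For which final conditions is the minimizer {\bf unique}, and how can one recognize it?
\end{description}

Our starting point is the work of Boscain, Duits, Rossi and Sachkov \cite{bdrs} on curve reconstruction in the Petitot--Citti--Sarti model of vision. Their results rest on Sachkov's theorem that two reflections decide the optimality of geodesics in $SE(2)$: the reflection of a planar arc in the perpendicular bisector of its chord, and the reflection in the midpoint of the chord. Ardentov and Hakavuori \cite{ah} later proved the same for the Cartan group. Both structures come from rolling: the first is a quotient of a rolling problem, and the second is the nilpotent approximation of \pp. Both proofs depend on estimates of elliptic functions that are specific to the problem. Here we give a structural reason why the two reflections suffice for rolling problems. For the ball on the plane, the result reads as follows.

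\begin{theorem}\label{t-intro}
Consider the problem \pball.
\begin{enumerate}
\item Take an elastica, parameterized by arclength, whose curvature $\kappa$ is not constant. Fix $\tau$ with $\kappa(\tau)\dot\kappa(\tau)\ne0$. Let $T_*$ be the smallest $T>0$ such that rolling along the arc $[\tau-T/2,\tau+T/2]$ steers $(0,0,1)$ to a point with
\begin{equation}\label{e-surface}
q_3\,(xq_1+yq_2)=0 .
\end{equation}
Then $T_*$ is finite and independent of $\tau$. An arbitrary arc of this elastica is a minimizer if and only if its length is at most $T_*$. If its length is less than $T_*$, it is the only minimizer.
\item The last two assertions also hold for circles, with $T_*$ the first positive root of the elementary equation \eqref{e-circle}. Straight segments are always minimizers.
\item A final point that does not satisfy \eqref{e-surface} is reached by exactly one minimizer. There are at most two minimizers, unless $q_3=xq_1+yq_2=0$ or $x=y=q_1=q_2=0$.
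\item For every $T$, the set of points that can be reached with length at most $T$ has a convex image under the map
\begin{equation}\label{e-coord}
(x,y,q)\mapsto\big(x^2+y^2,\ \ yq_1-xq_2,\ \ q_1^2+q_2^2,\ \ q_0\big),
\end{equation}
and the minimal length depends only on these four numbers.
\end{enumerate}
\end{theorem}

We prove this as a case of Theorems \ref{t-equiv} and \ref{t-main}. They cover the rolling of any two space forms of different curvatures, in dimension $2$ or $3$, and they contain the theorem of \cite{ah} as a degenerate case.

The method is as follows. Rolling balls of all radii $1/\lam$ along one curve of length $T$ gives an entire function $G(\lam)$ of exponential type at most $T/2$, with values in $S^3$ for real $\lam$. The final condition prescribes $G$ modulo a polynomial of degree four. To each geodesic we attach a quadratic form on a Paley--Wiener space. As long as the form is positive definite, no other function satisfies the same constraints. It degenerates exactly when a reflection produces a second arc with the same endpoints. We need neither elliptic functions nor conjugate points.

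Several ingredients are borrowed. The spectral parameter for elastic curves and rods is classical, see \cite{ckpp}. The growth of a development is used to recover length in \cite{hl}, and interpolation by $SU(2)$-valued functions of bounded degree is used in quantum control \cite{lyc}. Identity \eqref{e-key} follows a standard device for sphere-valued minimizers, as in \cite{ss}. The functions $h_z$ in Lemma \ref{l-four} are the reproducing kernels of de Branges \cite{db}.

Two things are not obtained. First, the quotient $\R^2\times SO(3)$ also has cut points where the two lifts are equally far from the origin, and we have no closed formula for them; see Corollary \ref{c-so3}. Second, for abnormal geodesics we give in general only a lower bound on the cut time. For rolling surfaces, this leaves out only the great circles when both surfaces are spheres.

The paper is organized in this way. Section \ref{s-model} introduces the general rolling problem \proll, and Section \ref{s-oc} describes its geodesics and their reflections. In Section \ref{s-type} we define an auxiliary interpolation problem \ptype\ and use it to study optimality. Section \ref{s-equiv} shows that the two problems have the same value. The main result and Theorem \ref{t-intro} are proved in Section \ref{s-main}.

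\section{The model of rolling space forms}\label{s-model}

We identify $\R^3$ with the imaginary part of the quaternions $\HH$. The complex unit $i$ commutes with $\HH$, and $\HH\otimes\C$ is the algebra of $2\times2$ complex matrices, with the operator norm. Quaternionic conjugation and the scalar product are extended $\C$-linearly, so that $a\bar a=\sca aa$. An entire function is {\it real} if it takes values in $\R$, $\R^N$ or $\HH$ on the real axis. By {\it type} we mean exponential type.

Fix $n\in\{2,3\}$ and a real monic polynomial $P$ of degree $4$, which must be even if $n=2$. For an entire function $f$, we denote by $[f]$ the polynomial of degree at most $3$ such that $(f-[f])/P$ is entire. We write $f_1\equiv f_2$ if $[f_1]=[f_2]$. Set
\[
W=\R^3,\quad U=S^3\quad\text{if }n=3;\qquad\qquad W=\spn(\qi,\qj),\quad U=\{e^{\theta\qk}\}\quad\text{if }n=2 .
\]
For a bounded control $w:[0,T]\to W$ and $\lam\in\C$, solve
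\begin{equation}\label{e-G}
\dot G(t,\lam)=\frac\lam2\,G(t,\lam)\,w(t),\qquad G(0,\lam)=1 .
\end{equation}
We call $G=G(T,\cdot)$ the {\it holonomy} of $w$. It is a real entire function, it equals $1$ at $\lam=0$, and it satisfies $\sca GG=1$. By Gronwall's lemma its type is at most $\frac12\int_0^T|w|\,dt$. Its {\it components} are the functions $\sca Ge$, $e\in\HH$.

Let $\cG$ be the group of quaternionic polynomials $g=g_0+g_1\lam+g_2\lam^2+g_3\lam^3$ with $\sca gg\equiv1$, multiplied modulo $P$. If $n=2$, we also require $g_0,g_2\in\spn(1,\qk)$ and $g_1,g_3\in W$. Then $[G]\in\cG$. We set $M=\cG/U$.
\begin{description}
\item[\proll] Fix $gU\in M$. Among the bounded controls $w:[0,T]\to W$, solve
\[
[G]\in gU,\qquad \int_0^T|w|\,dt\to\min\qquad(T\text{ free}).
\]
\end{description}
We denote the value of this problem by $d(g)$.

The group $\cG$ is connected: modulo a connected unipotent subgroup, it is a product of copies of $SU(2)$, $SL_2(\R)$, $SL_2(\C)$ and $U(1)$. The subspace $\lam W$ is invariant under conjugation by $U$, and its brackets of length at most three span the tangent space of $M$. Hence \proll\ is a homogeneous sub-Riemannian problem, with growth vector $(2,3,5)$ or $(3,6,9)$. In particular, minimizers exist and $d$ is continuous \cite{abb}.

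We shall use two functions on $M$, the Gram matrix and the determinant of the coefficients:
\[
\Gamma(g)=\big(\sca{g_a}{g_b}\big)_{0\le a,b\le3},\qquad D(g)=\det(g_0,g_1,g_2,g_3).
\]
The {\it rank} of $g$ is the rank of $\Gamma(g)$. The main examples are the following.

\begin{itemize}
\item {\bf Rolling space forms:} $P=(\lam^2-K_1)(\lam^2-K_2)$, with real $K_1\ne K_2$. The group defined like $\cG$, but modulo $\lam^2-K$, is a double cover of the group of direct isometries of the $n$-dimensional space form of curvature $K$. In it, \eqref{e-G} describes a parallel frame along a curve whose velocity has components $w$ in this frame. Rolling without slipping or twisting means that the two contact curves have the same $w$. Thus $M$ is a double cover of the space of contact configurations, and the cost is the length of either contact curve.
\item {\bf The ball on the plane:} $P=\lam^2(\lam^2-1)$ and $n=2$. With $w=u_2\qi-u_1\qj$, the remainder $[G]$ is determined by
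\begin{equation}\label{e-data}
G(0)=1,\qquad G'(0)=\tfrac12(y\qi-x\qj),\qquad G(\pm1)=(q_0+q_3\qk)\pm(q_1\qi+q_2\qj).
\end{equation}
So \proll\ is \pball. Here $D$ is a nonzero constant times $q_3(xq_1+yq_2)$, and \eqref{e-coord} gives affine coordinates for $\Gamma$.
\item {\bf The Cartan group:} $P=\lam^4$ and $n=2$.
\end{itemize}

\begin{remark}
In the problem $\mathbf{(P_{MEC})}$ of \cite{bdrs} with $\xi=1$, the cost is the length of the curve $(x+\cos\theta,y+\sin\theta)$. When a hyperbolic plane rolls along this curve, $\theta$ moves like a point of its circle at infinity \cite{blpt}. In this sense $\mathbf{(P_{MEC})}$ is a quotient of \proll\ with $P=\lam^2(\lam^2+1)$. We do not use this fact below.
\end{remark}

\section{Optimal control}\label{s-oc}

\subsection{Minimizers and geodesics}

From now on $|w|=1$, so that $T$ is the length. A {\it minimizer} is a solution of \proll. A {\it geodesic} is a trajectory whose sufficiently short arcs are minimizers. Its {\it cut time} $\tcut$ is the supremum of the $T$ for which it is a minimizer on $[0,T]$. By homogeneity, an arc is described by its control, with time shifted to start at $0$.

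\begin{definition}
A {\it multiplier} for $w$ is a nonzero polynomial $V=\eps\lam^2w(t)+\lam m(t)+p$, with $\eps\in\{0,1\}$ and $m(t),p\in\R^3$, such that
\begin{equation}\label{e-lax}
\dot V=\lam\,V\times w,\qquad\text{that is,}\qquad \eps\dot w=m\times w,\quad \dot m=p\times w,\quad \dot p=0 .
\end{equation}
If $n=2$ we require $m\in\R\qk$ and $p\in W$. The multiplier is {\it normal} if $\eps=1$ and {\it abnormal} if $\eps=0$. A geodesic is {\it abnormal} if it has an abnormal multiplier.
\end{definition}

We say that $w$ is a {\it helix} if $\dot w=m\times w$ for a constant vector $m$. This includes circles and lines.

\begin{proposition}\label{p-pmp}
Every minimizer has a normal multiplier, and hence is analytic. The abnormal geodesics are the lines if $n=2$, and the helices if $n=3$.
\end{proposition}

\begin{proof}
We apply the Pontryagin Maximum Principle \cite{as} on $\cG$, with target $gU$ and cost $\frac12\int|w|^2$. For remainders $a,b$ with imaginary coefficients, let $(a|b)$ be the coefficient of $\lam^3$ in $[\sca ab]$. This pairing is nondegenerate and invariant under conjugation by $\cG$. It identifies covectors with polynomials $V=v_0+\dots+v_3\lam^3$ with imaginary coefficients, where $v_0,v_2\in W$ and $v_1,v_3\in\R\qk$ if $n=2$.

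In the left trivialization, the adjoint equation is $\dot V\equiv\lam V\times w$ and the transversality condition is $v_3(T)=0$. Let $c$ be the coefficient of $\lam^3$ in $P$. Then $(V|\lam w)=\sca{v_2-cv_3}{w}$, and after rescaling $V$ the maximality condition reads $v_2-cv_3=\eps w$. The adjoint equation gives $\dot v_3=(v_2-cv_3)\times w=0$. Hence $v_3=0$, and we obtain \eqref{e-lax}.

Let $\eps=0$. Then $m\times w=0$, so $|m|$ is constant. If $m=0$, which is forced when $n=2$, then $w=\pm p/|p|$. Otherwise $w=\pm m/|m|$ and $\dot m=\pm p\times m/|m|$. In both cases $w(t)=\dot s(t)\,\hat w(s(t))$, where $\dot s=\pm1$, $s(0)=0$ and $\hat w$ is a line or a helix. The holonomy depends only on $s(T)$, so minimality forces $\dot s$ to be constant. Thus $w$ is a helix, and a line if $n=2$.

Finally, a helix $\dot w=m\times w$ has the normal multiplier $\lam^2w+\lam m$. If $n=3$ it has the abnormal multiplier $\lam w+m$. A line always has the abnormal multiplier $V=w$.
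\end{proof}

Conversely, every solution of \eqref{e-lax} with $\eps=1$ is a geodesic, defined for all times. For $n=2$, writing $w=\cos\theta\,\qi+\sin\theta\,\qj$ turns \eqref{e-lax} into the pendulum equation, so $\int w$ is an elastica. For $n=3$ it is a Kirchhoff rod.

{\bf From now on $V$ is a normal multiplier.} It is unique unless the geodesic is abnormal. By \eqref{e-G} and \eqref{e-lax}, for all $\lam\in\C$,
\begin{equation}\label{e-inter}
G(t,\lam)V(t,\lam)=V(0,\lam)G(t,\lam).
\end{equation}
The {\it spectral polynomial} $\Delta(\lam)=\sca VV$ is real, monic of degree $4$, and independent of $t$.

\subsection{Types of geodesics and reflections}

Let $\kappa^2=|\dot w|^2$. Since $\sca mw$ is constant, $\frac d{dt}\kappa^2=-2\frac d{dt}\sca pw$. There are two types of geodesics.
\begin{enumerate}
\item Type H: $\kappa$ is constant. Then either $p=0$, or $w$ moves at constant speed on a circle with axis $p$. So $w$ is a helix. Writing $\dot w=m_0\times w$ with $m_0$ constant, we have
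\begin{equation}\label{e-helix}
G=\big(C+S\,(\lam w(0)+m_0)\big)e^{-Tm_0/2},\qquad C=\cos\frac{T\rho}2,\quad S=\frac1\rho\sin\frac{T\rho}2,
\end{equation}
where $\rho^2=\sca{\lam w(0)+m_0}{\lam w(0)+m_0}$. The components of $G$ lie in $\spn(C,S,\lam S)$, so $D([G])=0$.
\item Type E: $\kappa$ is not constant. Such a geodesic is not abnormal. We call an arc of it {\it generic} if its midpoint is not a critical point of $\kappa^2$. These critical points are isolated.
\end{enumerate}

A unit quaternion $e$ is {\it admissible} if $n=3$, or if $n=2$ and $e\in\spn(1,\qk)\cup W$. For an arc $w:[0,T]\to W$ we set
\[
w^e(t)=-e\,w(T-t)\,e^{-1}.
\]
For $n=2$ these are, up to rotations, the reflections of the curve in the midpoint and in the perpendicular bisector of its chord.

\begin{lemma}\label{l-refl}
Let $w$ be a geodesic arc and let $e$ be admissible. Then $w^e$ is a geodesic arc, $-e^2\in U$, and the holonomy $G^e$ of $w^e$ satisfies
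\begin{equation}\label{e-refl}
G^e\cdot(-e^2)=G-2\sca Ge\,e .
\end{equation}
If the arc is generic, then $w^e\ne w$.
\end{lemma}

\begin{proof}
A multiplier for $w^e$ is $-eV(T-t)e^{-1}$. The solution of \eqref{e-G} for $w^e$ is $eG(T)^{-1}G(T-t)e^{-1}$, so $G^e=e\bar Ge^{-1}$. Now \eqref{e-refl} follows from $2\sca Ge=e\bar G+G\bar e$. If $w^e=w$, then $\kappa^2$ is symmetric about $T/2$.
\end{proof}

If $\sca Ge\equiv0$ for some $e\ne0$, then $e$ can be chosen admissible; for $n=2$, separate even and odd parts in $\lam$. The same is true if $\sca Ge$ vanishes identically. In particular, when $D([G])=0$ there is an admissible $e$ such that $w^e$ and $w$ have the same endpoint in $M$.

\section{Definition and study of \ptype}\label{s-type}

We now drop the requirement that $G$ comes from a curve, and we allow spheres of any dimension.
\begin{description}
\item[\ptype] Fix $g\in\cG$. Among all $N$ and all real entire functions $\Phi:\C\to\C^N$, solve
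\[
\sca\Phi\Phi=1,\qquad\Gamma([\Phi])=\Gamma(g),\qquad 2\cdot\mathrm{type}(\Phi)\to\min .
\]
\end{description}
In this section we show that geodesics solve this larger problem up to an explicit time. We use standard facts on Paley--Wiener and Hardy spaces \cite{levin}. In particular, an entire function of finite type that is integrable on $\R$ is integrable on every horizontal line, and tends to zero uniformly in horizontal strips.

\subsection{A quadratic form}

Let $\Delta$ be a real monic polynomial of degree $4$, with all roots in $|\lam|<R$. Let $\nu$ be the holomorphic square root of $\Delta$ on $|\lam|\ge R$ with $\nu\sim\lam^2$. Write $\int_\pm$ for the integral from left to right along $\im\lam=\pm R$. For $f$ entire of finite type with $\lam^2f\in L^1(\R)$, set
\[
\Lambda(f)=\frac12\Big(\int_++\int_-\Big)f\,\nu\,d\lam .
\]
This does not depend on $R$, and it is real when $f$ is real.

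\begin{definition}
Let $\cH_T$ be the Hilbert space of scalar real entire functions $h$ of type at most $T/2$, with finite norm $\|\lam^3h\|_{L^2(\R)}$. We set
\[
B(h_1,h_2)=\Lambda(Ph_1h_2),\qquad T_*(\Delta)=\sup\{T>0\ |\ B\ge0\text{ on }\cH_T\}.
\]
We denote by $\cN_T$ the kernel of the bilinear form $B$ on $\cH_T$.
\end{definition}

The spaces $\cH_T$ increase with $T$, while the formula for $B$ does not involve $T$.

\begin{lemma}\label{l-form}
The space $\cN_T$ is finite-dimensional. The time $T_*\in(0,+\infty]$ depends continuously on $\Delta$. If $T<T_*$, then $B$ is positive definite on $\cH_T$. If $T_*<+\infty$, then $B\ge0$ on $\cH_{T_*}$ and $\cN_{T_*}\ne0$.
\end{lemma}

The proof is a compactness argument, given in Appendix \ref{a-form}.

\subsection{The holonomy of a geodesic}

Fix a geodesic arc of length $T>0$, with multiplier $V$, spectral polynomial $\Delta$ and holonomy $G$. Since $V^2=-\nu^2$, the elements
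\[
\Pi_\pm(t,\lam)=\tfrac12\big(1\mp iV(t,\lam)/\nu(\lam)\big),\qquad|\lam|\ge R,
\]
are complementary idempotents. They are holomorphic at $\lam=\infty$ and satisfy $\Pi_\pm V=\pm i\nu\,\Pi_\pm$ and $\bar\Pi_\pm=\Pi_\mp$. By \eqref{e-inter} we can define
\[
E_\pm(t)=\Pi_\pm(0)G(t)=G(t)\Pi_\pm(t).
\]
From $\lam w=V/\lam-m-p/\lam$ we get
\[
\dot E_\pm=\tfrac12E_\pm\big(\pm i\nu/\lam-m-p/\lam\big)=E_\pm\big(\pm i\lam/2+O(1)\big).
\]
Applying Gronwall's lemma to $e^{\mp i\lam t/2}E_\pm$, forward and backward in time, we find $c>0$ such that
\begin{equation}\label{e-growth}
c\,e^{\mp T\im\lam/2}\le\|E_\pm(T,\lam)\|\le c^{-1}e^{\mp T\im\lam/2}\qquad\text{for }|\lam|\ge R .
\end{equation}
Below, $E_\pm$ stands for $E_\pm(T,\cdot)$.

\begin{lemma}\label{l-inj}
The type of $G$ is exactly $T/2$. Two geodesic arcs with the same holonomy coincide.
\end{lemma}

\begin{proof}
The first claim follows from $G=E_++E_-$ and \eqref{e-growth}. So a second arc $\tilde w$ with holonomy $G$ also has length $T$. Since $G\bar G=1$,
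\[
\tilde\Pi_\pm(0)\,\Pi_\mp(0)=\tilde E_\pm\,\bar E_\pm .
\]
The left side is holomorphic at infinity, and the right side decays exponentially as $\lam\to\pm i\infty$. Hence both vanish, and $\tilde\Pi_+(0)=\tilde\Pi_+(0)\Pi_+(0)=\Pi_+(0)$.

Thus $G$ determines $V/\nu$ at $t=0$. Write $V/\nu=\sum_{j\ge0}z_j(t)\lam^{-j}$, so that $z_0=w$. By \eqref{e-lax}, $\dot z_j=z_{j+1}\times z_0$. So the vectors $z_j(0)$ determine all derivatives of $w$ at $0$, and $\tilde w=w$ by analyticity.
\end{proof}

\begin{definition}
Let $\cS_T$ be the space of scalar real entire functions $f$ of type at most $T/2$ such that $f/(\lam+i)\in L^2(\R)$ and $\Lambda(fh)=0$ for all $h\in\cH_T$.
\end{definition}

This space depends on $\Delta$ and $T$, but not on $P$. By the definitions,
\begin{equation}\label{e-kernel}
P\,\cN_T=\{f\in\cS_T\ |\ f\equiv0\}.
\end{equation}

\begin{lemma}\label{l-orth}
The components of $G$ belong to $\cS_T$.
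\end{lemma}

\begin{proof}
They are bounded on $\R$. Let $h\in\cH_T$, and write
\[
E_+h\,\nu=\big(e^{-iT\lam/2}E_+\big)\cdot\big(e^{iT\lam/2}\lam^3h\big)\cdot\big(\nu/\lam^3\big).
\]
In the half-plane $\im\lam>R$ the first factor is bounded, by \eqref{e-growth}, and the other two belong to the Hardy space $H^2$. The product is in $H^1$, so $\int_+E_+h\nu=0$. In the same way $\int_-E_-h\nu=0$. Since $2\nu E_\pm=\nu G\mp iV(0)G$, the sum of these two identities is
\[
\Lambda(Gh)=\frac i2\Big(\int_+-\int_-\Big)V(0)\,G\,h\,d\lam .
\]
The last integrand is entire, of finite type and integrable on $\R$. So the right side is zero by Cauchy's theorem.
\end{proof}

The next statement is the key to global optimality.

\begin{proposition}\label{p-key}
Assume $T\le T_*(\Delta)$, and regard $\HH$ as a subspace of $\R^N$. Let $\Phi:\C\to\C^N$ be real entire, of type at most $T/2$, with $\sca\Phi\Phi=1$ and $\Phi\equiv G$. Then all components of $F=(\Phi-G)/P$ belong to $\cN_T$. In particular, $\Phi=G$ if $T<T_*$.
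\end{proposition}

\begin{proof}
On $\R$ we have $F=O(\lam^{-4})$, so its components $F_1,\dots,F_N$ are in $\cH_T$. The equality $\sca\Phi\Phi=\sca GG$ gives $P\sca FF=-2\sca GF$. By Lemma \ref{l-orth},
\begin{equation}\label{e-key}
\sum_{a=1}^NB(F_a,F_a)=-2\,\Lambda\big(\sca GF\big)=0 .
\end{equation}
We conclude by Lemma \ref{l-form}.
\end{proof}

\subsection{Computation of the kernel}

We now show that Lemma \ref{l-orth} usually accounts for the whole of $\cS_T$.

\begin{lemma}\label{l-four}
Let $\cK\subset\cS_T$ be a four-dimensional space of functions bounded on $\R$, containing the components of $G$. Then $\cK=\cS_T$.
\end{lemma}

\begin{proof}
Choose four real points such that evaluation at them is injective on $\cK$. The statement does not involve $P$, and Lemma \ref{l-form} holds for any real monic quartic. So in this proof we take for $P$ the monic polynomial with these four roots. By \eqref{e-kernel}, it is enough to prove that $\cN_T=0$, since then $\dim\cS_T\le4$.

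\medskip\noindent{\bf STEP 1: two auxiliary functions.}
Let $f$ be a column vector whose entries form a basis of $\cK$. Their remainders form a basis of the polynomials of degree at most $3$. Hence there is a constant real matrix $A$ such that
\[
Y=(\lam-A)f/P
\]
is entire. On $\R$ we have $Y=O(\lam^{-3})$. Since $\cK\subset\cS_T$,
\begin{equation}\label{e-Y}
\Lambda(PYh)=0\qquad\text{whenever }h\in\cH_T\text{ and }\lam h\in\cH_T .
\end{equation}
Some two entries of $Y$, say $Y_1$ and $Y_2$, are linearly independent over the rational functions. Indeed, otherwise the entries of $f=P(\lam-A)^{-1}Y$ would all be rational multiples of one function. Since $\sca GG=1$, each component of $G$ would then have a rational square. Being entire and bounded on $\R$, it would be constant, against Lemma \ref{l-inj}.

\medskip\noindent{\bf STEP 2: the kernel is trivial.}
For $z\in\R$ define $h_z\in\cH_T$ by
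\[
h_z(\lam)=\frac{Y_1(\lam)Y_2(z)-Y_2(\lam)Y_1(z)}{\lam-z}.
\]
If $h\in\cH_T$ and $h(z)=0$, then \eqref{e-Y} applied to $h/(\lam-z)$ gives $B(h_z,h)=0$.

Suppose that $0\ne\varphi\in\cN_T$. If $\varphi(z)\ne0$, then $\cH_T$ is spanned by $\varphi$ and the functions vanishing at $z$. Hence $h_z\in\cN_T$. On the other hand, the $h_z$ with $Y_1(z)\ne0$ are linearly independent. Indeed, by STEP 1 a relation $\sum c_jh_{z_j}=0$ implies $\sum c_jY_1(z_j)/(\lam-z_j)=0$, so all $c_j$ vanish. Thus $\cN_T$ has infinite dimension, which contradicts Lemma \ref{l-form}.
\end{proof}

\begin{corollary}\label{c-det}
Assume that the arc is generic, or that $D([G])\ne0$. Then $\cS_T$ has dimension $4$ and consists of the components of $G$. Moreover, $\cN_T\ne0$ if and only if $D([G])=0$.
\end{corollary}

\begin{proof}
We claim that $\sca Ge$ is not identically zero for $e\ne0$. This is clear if $D([G])\ne0$. If the arc is generic and $\sca Ge=0$, take $e$ admissible. Then \eqref{e-refl} at $\lam=0$ gives $-e^2=1$, so $G^e=G$. By Lemma \ref{l-inj} we get $w^e=w$, against Lemma \ref{l-refl}. The claim is proved, and we conclude by Lemma \ref{l-four} and \eqref{e-kernel}.
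\end{proof}

\subsection{Optimality of geodesics}

\begin{proposition}\label{p-opt}
Consider a geodesic with spectral polynomial $\Delta$, and let $T_*=T_*(\Delta)$.
\begin{enumerate}
\item Every arc of length $T\le T_*$ is a minimizer. If $T<T_*$, it is the only minimizer between its endpoints.
\item Assume that the geodesic is of type E, and let $\tau$ be a noncritical point of $\kappa^2$. Then $T_*$ is the smallest $T>0$ such that $D([G])=0$ for the arc $[\tau-T/2,\tau+T/2]$, and $T_*=+\infty$ if there is none.
\item If the geodesic is of type E, no arc of length $T>T_*$ is a minimizer.
\end{enumerate}
\end{proposition}

\begin{proof}
1. Let $T<T_*$, and let $\tilde w$ be a minimizer with the same endpoints. Its holonomy $\tilde G$ has type at most $T/2$, and $\tilde Gc\equiv G$ for some $c\in U$. By Proposition \ref{p-key}, $\tilde Gc=G$. Setting $\lam=0$ gives $c=1$, so $\tilde w=w$ by Lemma \ref{l-inj}. The case $T=T_*$ follows by continuity of $d$.

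2. All these arcs are generic and have the same $\Delta$. Apply Corollary \ref{c-det} and Lemma \ref{l-form}.

3. Suppose that $w$ is a minimizer on $[0,T]$. Choose a generic subarc $[t_1,t_1+T_*]\subset(0,T)$. By part 2 its determinant vanishes. So one of its reflections is a different arc with the same length and endpoints. Substituting it for the subarc, we get a different minimizer that agrees with $w$ on $[0,t_1]$. This is impossible, because minimizers are analytic.
\end{proof}

\begin{corollary}\label{c-unique}
The set $\{D\ne0\}$ is open and dense in $M$. Each of its points is reached by a unique minimizer, which is of type E and has length $T<T_*(\Delta)$.
\end{corollary}

\begin{proof}
The analytic function $D$ is not identically zero, by part 2 above, and $M$ is connected. A minimizer to a point with $D\ne0$ cannot be of type H. So $T\le T_*$ by part 3. By Corollary \ref{c-det} we have $\cN_T=0$, hence $T<T_*$. Uniqueness follows from part 1.
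\end{proof}

\section{Equivalence of problems}\label{s-equiv}

The matrices $\Gamma(g)$, $g\in\cG$, form a convex set. Indeed, they are the positive semidefinite matrices $\Gamma$ with $\sum\Gamma_{ab}\lam^{a+b}\equiv1$ and, if $n=2$, with $\Gamma_{ab}=0$ for $a+b$ odd. Given such a matrix, the coefficients of the corresponding $g$ are the columns of $O\,\Gamma^{1/2}$, with $O$ orthogonal. If $n=2$, this is applied separately to the even and odd blocks.

\begin{theorem}\label{t-equiv}
For every $g\in\cG$, the problems \proll\ and \ptype\ have the same value. In particular, $d(g)$ depends only on $\Gamma(g)$. For every $T$, the set $\{\Gamma(g)\ |\ d(g)\le T\}$ is convex.
\end{theorem}

\begin{proof}
The holonomy of a minimizer is a competitor in \ptype. Conversely, let $\Phi$ be a competitor of type at most $T/2$, with $T>0$ and $N\ge4$. We must prove that $d(g)\le T$.

Assume first that $D(g)\ne0$, and let $G$ be the holonomy of the minimizer. Since $\Gamma([\Phi])=\Gamma([G])$, after an orthogonal transformation of $\R^N$ we have $\Phi\equiv G$. If $T<d(g)$, then Corollary \ref{c-unique} and Proposition \ref{p-key} give $\Phi=G$. This is impossible, because $G$ has type $d(g)/2$.

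In general, let $G_0$ be the holonomy of a generic arc of length at most $T$ with $D([G_0])\ne0$. For $0<s<1$, the function
\[
\Phi_s=\big(\sqrt{1-s}\,\Phi,\ \sqrt s\,G_0\big)
\]
has type at most $T/2$ and satisfies $\sca{\Phi_s}{\Phi_s}=1$. Its Gram matrix $\Gamma_s=(1-s)\Gamma(g)+s\Gamma([G_0])$ is positive definite. Write $g=O\,\Gamma(g)^{1/2}$ as above, and let $g^s=O\,\Gamma_s^{1/2}$. By the first case $d(g^s)\le T$. Since $g^s\to g$ as $s\to0$, we get $d(g)\le T$.

For convexity, form the same direct sum from the holonomies of two curves of length at most $T$.
\end{proof}

\section{Cut time and uniqueness of minimizers}\label{s-main}

We can now answer {\bf Q1} and {\bf Q2} for the general problem.

\begin{theorem}[main result]\label{t-main}
Consider the problem \proll, for any $n$ and $P$ as in Section \ref{s-model}.
\begin{enumerate}
\item Every geodesic that is not abnormal satisfies $\tcut=T_*(\Delta)$. In particular, its cut time does not depend on the starting point. For type E, this time is the first zero of $D$ described in Proposition \ref{p-opt}. An abnormal geodesic satisfies $\tcut\ge T_*(\Delta)$ for each of its normal multipliers.
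\item A point of rank $4$ is reached by exactly one geodesic arc of length $T\le T_*(\Delta)$, and this arc is the only minimizer.
\item Let $g$ have rank $3$, and let $e$ be a unit vector orthogonal to its coefficients. If a minimizer $w$ to $g$ is not abnormal, which is automatic for $n=2$, then the minimizers to $g$ are exactly $w$ and $w^e$. They are distinct if the arc is generic.
\end{enumerate}
\end{theorem}

\begin{proof}
1. By Proposition \ref{p-opt}, it remains to prove $\tcut\le T_*$ for a circle $w$ when $n=2$. Let $T<\tcut$. Since minimizers are analytic, $w|_{[0,T]}$ is the only minimizer to its endpoint. Approximate this endpoint by points with $D\ne0$. Let $w_j$ be the minimizers to these points, with lengths $T_j$ and multipliers $V_j$. Then $T_j\to T$, and $T_j<T_*(\Delta_j)$ by Corollary \ref{c-unique}.

Rescale the time intervals to $[0,T]$. Every weak limit of the $w_j$ in $L^2$ is a minimizer, hence equals $w$. The norms converge, so $w_j\to w$ strongly. Now divide $V_j$ by $1+|m_j(0)|+|p_j|$, and pass to the limit along a subsequence in the integral form of \eqref{e-lax}. We obtain a nonzero multiple of a multiplier for $w$. The circle is not abnormal, so the divisors stay bounded and $\Delta_j\to\Delta$ along this subsequence. By Lemma \ref{l-form}, $T\le T_*(\Delta)$.

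2. This follows from Corollary \ref{c-unique} and part 1 of Proposition \ref{p-opt}.

3. Endpoints of lines have rank at most $2$, which gives the assertion about $n=2$. By Lemma \ref{l-refl}, $w^e$ is a minimizer. By part 1, the length of $w$ satisfies $T\le T_*$. If $T<T_*$, then $w$ is the only minimizer and we are done.

Let $T=T_*$. Then $\dim\cS_T=4$: for type E apply Corollary \ref{c-det} to a generic arc of the same length, and for circles see Appendix \ref{a-circle}. The map $f\mapsto[f]$ has rank at least $3$ on $\cS_T$. So by \eqref{e-kernel} the space $P\cN_T$ is spanned by one function $f$.

Let $\tilde G$ be the holonomy of any minimizer, and take $c\in U$ with $\tilde Gc\equiv G$. We may assume $g=[G]$. By Proposition \ref{p-key}, $\tilde Gc=G+fv$ for some $v\in\HH$. Taking squared norms gives
\[
2\sca Gv+|v|^2f=0 .
\]
If $v\ne0$, then $\sca Gv\equiv0$, so $v$ is parallel to $e$ and $fv=-2\sca Ge e$. Hence $\tilde Gc$ is either $G$ or $G^e\cdot(-e^2)$. Setting $\lam=0$ identifies $c$, and Lemma \ref{l-inj} shows that the minimizer is $w$ or $w^e$.
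\end{proof}

If $P=(\lam^2-K_1)(\lam^2-K_2)$ with $K_1\le0$ and $K_1\neq K_2$, then lines have $\tcut=+\infty$, since their contact curves minimize length in the first space form. For $n=2$, Theorem \ref{t-main} then gives the cut time of every other geodesic.

\subsection{The ball on the plane}

Let $n=2$ and $P=\lam^2(\lam^2-1)$. After a rotation, the angle of $w$ satisfies $\ddot\theta=-s^2\sin\theta$ with $s\ge0$, and
\[
\Delta=\lam^4+2E\lam^2+s^4,\qquad E=\tfrac12\dot\theta^2-s^2\cos\theta .
\]
When $E=\pm s^2$, the function $\nu=\lam^2\pm s^2$ is entire, and
\begin{equation}\label{e-real}
B(h,h)=\int_\R\lam^2(\lam^2-1)(\lam^2\pm s^2)\,h^2\,d\lam .
\end{equation}
In this case $T_*=+\infty$ if and only if the weight is nonnegative, that is, if and only if $\nu=\lam^2-1$. Indeed, suppose that the weight is negative at $\lam_0$. Then $B(h,h)<0$ for $h=\psi(L(\lam-\lam_0))$, where $\psi\ne0$ is a real Schwartz function of finite type and $L$ is large.

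\begin{proof}[Proof of Theorem \ref{t-intro}]
By \eqref{e-data}, the equation $D=0$ is \eqref{e-surface}, and the points of rank at most $2$ are those excluded in part 3. So everything follows from Proposition \ref{p-opt}, Theorems \ref{t-equiv} and \ref{t-main} and Appendix \ref{a-circle}, except that $T_*$ is finite.

For the separatrix $E=s^2$, finiteness follows from \eqref{e-real}. For any other elastica that is not a line, $w$ is periodic and not constant. Its displacement in time $T$ is then at most $cT+O(1)$, with $c<1$. On the other hand, $d(x,y,q)\le\sqrt{x^2+y^2}+O(1)$ because $S^3$ is compact. So long arcs are not minimizers.
\end{proof}

We finally return to \pp, where the orientation lies in $SO(3)$. The second part of the next statement shows that, in the small-amplitude regime of \cite{ms,mp}, the reflections give the exact cut time on $\R^2\times SO(3)$ too.

\begin{corollary}\label{c-so3}
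An arc of elastica of length $T$, ending at $(x,y,q)$, solves \pp\ if and only if it solves \pball\ and $T\le d(x,y,-q)$. If $q_3(xq_1+yq_2)\ne0$, then \pp\ has at most two solutions.

Fix $s>0$, and let $\theta$ oscillate with amplitude $a>0$. If $s\ne1$ and $a$ is small enough, the cut time for \pp\ equals $T_*$. If $s=1$, it tends to $+\infty$ as $a\to0$.
\end{corollary}

\begin{proof}
The value of \pp\ is $\min\{d(x,y,q),d(x,y,-q)\}$, which gives the first part. As $a\to0$ we have $\Delta\to(\lam^2-s^2)^2$. By Lemma \ref{l-form} and \eqref{e-real}, $T_*$ has a finite limit if $s\ne1$, and tends to $+\infty$ if $s=1$. At the endpoint of a segment of length $T$ we have $d(x,y,-q)>T$, because the segment is the only shortest planar path. By continuity, this inequality persists for small $a$, uniformly for bounded $T$.
\end{proof}

\appendix

\section{Explicit expression of the cut time for circles}\label{a-circle}

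Let $n=2$, and consider a circle of curvature $\kappa\ne0$. Then $V=\lam^2w+\lam\kappa\qk$ and $\nu=\lam\rho$, where $\rho=\sqrt{\lam^2+\kappa^2}\sim\lam$. With $C$ and $S$ as in \eqref{e-helix}, we claim that
\[
\cS_T=\spn(C,\ S,\ \lam S,\ f),\qquad f=\frac{S(0)C-C(0)S}{\lam}.
\]
These four functions are bounded on $\R$. They are linearly independent, because $C/S$ is not rational and $(C(0),S(0))\ne(0,0)$. The first three span the components of $G$. By Lemma \ref{l-four}, it remains to check that $f\in\cS_T$.

Let $h\in\cH_T$. The functions $C\pm i\rho S=e^{\pm iT\rho/2}$ satisfy \eqref{e-growth}. As in Lemma \ref{l-orth},
\[
\int_\pm(C\pm i\rho S)\,h\rho\,d\lam=0,\qquad\int_\pm(C\pm i\rho S)\,h\,d\lam=0 .
\]
Add the first two identities and subtract the last two. The terms with entire integrands cancel, and we get $(\int_++\int_-)Ch\rho=(\int_++\int_-)Sh\rho=0$. Hence $\Lambda(fh)=0$, and the claim is proved.

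By \eqref{e-kernel}, $T_*$ is the first time at which $P$ divides a nonzero combination of the even functions $C,S$, or of the odd functions $\lam S,f$. For the ball on the plane, let $C_0,S_0$ and $C_1,S_1$ be the values at $\lam=0$ and $\lam=1$, that is, at $\rho^2=\kappa^2$ and $\rho^2=\kappa^2+1$. Set $\delta=C_1S_0-C_0S_1$. The even condition is $\delta=0$. The odd condition is $S_0f(1)=S_1f'(0)$, where $f(1)=\delta$ and $f'(0)=-(T/2-S_0C_0)/(2\kappa^2)$. Thus $T_*$ is the first positive root of
\begin{equation}\label{e-circle}
\delta\cdot\Big(2\kappa^2S_0\,\delta+S_1\big(T/2-S_0C_0\big)\Big)=0 .
\end{equation}

\section{Proof of Lemma \ref{l-form}}\label{a-form}

In this appendix $\|\cdot\|$ is the norm of $L^2(\R)$.

\medskip\noindent{\bf STEP 1:} $B$ is a compact perturbation of the scalar product of $\cH_T$.

By the Paley--Wiener theorem, each $h\in\cH_T$ is the Fourier transform of a function in the Sobolev space $H^3_0(-T/2,T/2)$. For $j=0,1,2$, Poincar\'e's inequality gives $\|\lam^jh\|\le T\|\lam^{j+1}h\|$, and Rellich's theorem shows that $h\mapsto\lam^jh$ is compact from $\cH_T$ to $L^2(\R)$. The $L^2$ norm of $h$ on the lines $\im\lam=\pm R$ is at most $e^{RT/2}\|h\|$.

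Write $P\nu=\lam^6+Q+r$, where $Q$ is a polynomial of degree at most $5$ and $r=O(1/\lam)$. Moving the polynomial terms to the real axis, we get
\[
B(h,h)=\|\lam^3h\|^2+K(h),\qquad K(h)=\int_\R Qh^2\,d\lam+\frac12\Big(\int_++\int_-\Big)rh^2\,d\lam .
\]
By the facts above, $K$ is a compact quadratic form on $\cH_T$. Its norm tends to $0$ as $T\to0$, and it depends on $\Delta$ continuously in norm. Hence $\dim\cN_T<\infty$ and $T_*>0$.

\medskip\noindent{\bf STEP 2:} $B$ is positive definite on $\cH_T$ for $T<T_*$.

Take $T<T'<T_*$, and suppose that $B(h,h)=0$ with $0\ne h\in\cH_T$. For $0<s<(T'-T)/2$, the functions $h\cos s\lam$ and $h\sin s\lam$ belong to $\cH_{T'}$, and
\[
B(h\cos s\lam,h\cos s\lam)+B(h\sin s\lam,h\sin s\lam)=B(h,h)=0 .
\]
Since $B\ge0$ on $\cH_{T'}$, all these functions lie in $\cN_{T'}$. This contradicts $\dim\cN_{T'}<\infty$.

\medskip\noindent{\bf STEP 3:} if $T_*<+\infty$, then $B\ge0$ on $\cH_{T_*}$ and $\cN_{T_*}\ne0$.

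Every $h\in\cH_{T_*}$ is the limit of $h(s\lam)\in\cH_{sT_*}$ as $s\uparrow1$, so $B(h,h)\ge0$. Now take $T_j\downarrow T_*$ and unit vectors $h_j\in\cH_{T_j}$ with $B(h_j,h_j)<0$. A subsequence converges weakly to some $h\in\cH_{T_*}$. By compactness, $K(h)=\lim K(h_j)\le-1$. Hence $h\ne0$ and $B(h,h)\le0$, so $h\in\cN_{T_*}$.

\medskip\noindent{\bf STEP 4:} $T_*$ is continuous.

If $T>T_*(\Delta)$, then $B$ takes a negative value on $\cH_T$. If $T<T_*(\Delta)$, then $B$ is coercive on $\cH_T$, by STEPS 1 and 2. Both properties persist under small changes of $\Delta$.\hfill$\square$

\begin{thebibliography}{99}

\bibitem{abb} A. Agrachev, D. Barilari, U. Boscain, {\it A Comprehensive Introduction to Sub-Riemannian Geometry}, Cambridge University Press, 2020.

\bibitem{as} A. Agrachev, Yu. Sachkov, {\it Control Theory from the Geometric Viewpoint}, Springer, 2004.

\bibitem{ah} A. Ardentov, E. Hakavuori, Cut time in the sub-Riemannian problem on the Cartan group, {\it ESAIM Control Optim. Calc. Var.} 28 (2022); arXiv:2107.06730.

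\bibitem{aw} A. M. Arthurs, G. R. Walsh, On Hammersley's minimum problem for a rolling sphere, {\it Math. Proc. Cambridge Philos. Soc.} 99 (1986), 529--534.

\bibitem{blpt} G. Bor, M. Levi, R. Perline, S. Tabachnikov, Tire tracks and integrable curve evolution, {\it Int. Math. Res. Not.} (2020), 2698--2768.

\bibitem{bdrs} U. Boscain, R. Duits, F. Rossi, Yu. Sachkov, Curve cuspless reconstruction via sub-Riemannian geometry, {\it ESAIM Control Optim. Calc. Var.} 20 (2014), 748--770; arXiv:1203.3089.

\bibitem{db} L. de Branges, {\it Hilbert Spaces of Entire Functions}, Prentice-Hall, 1968.

\bibitem{ckpp} A. Chern, F. Kn\"oppel, F. Pedit, U. Pinkall, Commuting Hamiltonian flows of curves in real space forms, in {\it Integrable Systems and Algebraic Geometry}, Vol. 1, Cambridge University Press, 2020.

\bibitem{hl} B. Hambly, T. Lyons, Uniqueness for the signature of a path of bounded variation and the reduced path group, {\it Ann. of Math.} 171 (2010), 109--167.

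\bibitem{ham} J. M. Hammersley, Oxford commemoration ball, in {\it Probability, Statistics and Analysis}, London Math. Soc. Lecture Note Ser. 79, 1983, 112--142.

\bibitem{jur} V. Jurdjevic, The geometry of the plate-ball problem, {\it Arch. Rational Mech. Anal.} 124 (1993), 305--328.

\bibitem{jz} V. Jurdjevic, J. Zimmerman, Rolling sphere problems on spaces of constant curvature, {\it Math. Proc. Cambridge Philos. Soc.} 144 (2008), 729--747.

\bibitem{levin} B. Ya. Levin, {\it Lectures on Entire Functions}, American Mathematical Society, 1996.

\bibitem{lyc} G. H. Low, T. J. Yoder, I. L. Chuang, Methodology of resonant equiangular composite quantum gates, {\it Phys. Rev. X} 6 (2016), 041067.

\bibitem{mp} A. P. Mashtakov, A. Yu. Popov, Asymptotics of Maxwell time in the plate-ball problem, arXiv:1208.3328.

\bibitem{ms} A. P. Mashtakov, Yu. L. Sachkov, Extremal trajectories and the asymptotics of the Maxwell time in the problem of the optimal rolling of a sphere on a plane, {\it Sb. Math.} 202 (2011), 1347--1371.

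\bibitem{sac} Yu. L. Sachkov, Maxwell strata and symmetries in the problem of optimal rolling of a sphere over a plane, {\it Sb. Math.} 201 (2010), 1029--1051.

\bibitem{survey} Yu. L. Sachkov, Left-invariant optimal control problems on Lie groups that are integrable by elliptic functions, {\it Russian Math. Surveys} 78 (2023), 65--163.

\bibitem{ss} E. Sandier, I. Shafrir, On the uniqueness of minimizing harmonic maps to a closed hemisphere, {\it Calc. Var. Partial Differential Equations} 2 (1994), 113--122.

\end{thebibliography}

\end{document}
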